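# The conformal bootstrap for boundary Liouville theory for all 0 < γ < 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillarmou, Rhodes and Wu proved the conformal bootstrap for Liouville theory on bordered surfaces. For positive bulk cosmological constant their theorem requires γ < √2, and the conformal blocks are shown to converge for almost every value of the spectral parameters. We prove the bootstrap formula for all γ ∈ (0,2). We also prove that the blocks converge for every real value of the spectral parameters, in every genus.

## 1. Introduction

Throughout, $\gamma\in(0,2)$, $Q=\frac\gamma2+\frac2\gamma$, $c_L=1+6Q^2$, $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$, and $\Delta(p)=\Delta_{Q+ip}=\frac14(Q^2+p^2)$.

### 1.1 Previous results

On closed surfaces the bootstrap is due to Guillarmou, Kupiainen, Rhodes and Vargas [GKRV1, GKRV2]. Wu [Wu] treated the annulus cut along an interior circle.

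For general bordered surfaces, the best result I know is the theorem of Guillarmou, Rhodes and Wu [GRW2, Thm. 10.4]. It assumes $\gamma<\sqrt2$ unless the bulk cosmological constant $\mu$ vanishes. For $\gamma\ge\sqrt2$ the bulk chaos has infinite mean near the boundary, and their description of the boundary Hamiltonian by a quadratic form breaks down (see the introduction of [GRW1]). A recent physics treatment is [CER].

In general topology, the block series is known to converge for almost every spectral parameter [GKRV2, GRW2, BGKRX]. Pointwise convergence is known in special topologies: see [GRSS], [Wu], and the results on the four-point sphere and one-point torus reported in [GRW1].

### 1.2 Setting

Let $\Sigma$ be a compact connected Riemann surface with Neumann boundary. It carries interior insertions $(x_i,\alpha_i)$ and boundary insertions $(s_j,\beta_j)$, with all weights less than $Q$. The boundary cosmological constant $\mu^{\rm b}\ge0$ is locally constant away from the $s_j$.

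Cut $\Sigma$ along $L$ circles and $L^+$ half-circles, disjoint and analytically parametrised, into building blocks $\mathcal P$ as in [GRW2, §5]. Let $\mathcal P^\#$ be the double of $\mathcal P$ along its Neumann boundary, or $\mathcal P\sqcup\overline{\mathcal P}$ if that boundary is empty. Each component of $\mathcal P^\#$ is a sphere with $b\ge1$ holes and $3-b$ marked points.

The metric $g$ is *admissible*: it extends smoothly to the double and equals $|dz|^2/|z|^2$ near each cut, in the coordinate given by the parametrisation. As in [GRW2], we assume for each block that
$$\mathsf s(\mathcal P):=\sum_{x_i\in\mathcal P}\alpha_i+\tfrac12\sum_{s_j\in\mathcal P}\beta_j-\tfrac Q2\chi(\mathcal P^\#)>0.\tag{1.1}$$

**Structure constants.** Fill each cut of $\mathcal P$ with a disc or half-disc carrying an insertion of weight $\lambda_j$. The result is a sphere with three insertions, a disc with one bulk and one boundary insertion, or a disc with three boundary insertions. Let $C_{\mathcal P}(\boldsymbol\lambda)$ be the corresponding structure constant (DOZZ, Hosomichi or Ponsot–Teschner), multiplied by the metric factor that gluing and Weyl covariance produce [GRW2, §10.2]. It is an explicit meromorphic function for all $\gamma\in(0,2)$ [KRV, ARSZ]. Its normalisation is fixed by (A5) below.

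**Conformal blocks.** Let $M_p$ be the Verma module of central charge $c_L$ and weight $\Delta(p)$, with highest weight vector $\mathsf v$. Its Shapovalov form is positive definite for $p\ge0$. Let $(e_i(p))$ be the orthonormal basis obtained by Gram–Schmidt from the PBW basis $(L_{-\nu}\mathsf v)$. For $v=\sum_{n\ge-N}v_nz^{n+1}\partial_z$, put $L(v)=\sum v_nL_n$.

Consider a sphere with holes $\psi_k(\mathbb D)$, $1\le k\le b$, and $3-b$ marked points $x$ of conformal weights $\Delta_x$. Its three-point functional $\omega$ on $\bigotimes_kM_{p_k}$ satisfies $\omega(\mathsf v^{\otimes b})=1$ and
$$\omega\circ\sum_kL^{(k)}(\psi_k^*v)=\Lambda(v)\,\omega,\qquad \Lambda(v)=\frac{c_L}{12}\sum_k\operatorname{Res}_0(\psi_k^*v\cdot{\rm S}\psi_k)-\sum_x\Delta_xv'(x).\tag{1.2}$$
Here ${\rm S}$ is the Schwarzian derivative, and $v$ is any meromorphic vector field that has poles only at the $\psi_k(0)$ and vanishes at the marked points.

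Let $z_1$ be the centre of a hole and $z_2,z_3$ the other two special points. With $v=(z-z_1)^{1-n}(z-z_2)(z-z_3)\partial_z$, equation (1.2) removes an $L_{-n}$ at $z_1$ and lowers the total level. So every solution of (1.2) is a multiple of $\omega$. This is the recursion that defines $\omega$ in [GRW2, Prop. 9.5].

Now take a closed surface cut into such spheres, with the coordinates on the two sides of each cut related by $z\mapsto1/z$. Its conformal block is
$$\mathcal F(\mathbf p)=\sum_{(i_C)}\ \prod_{\text{spheres}}\omega\Big(\bigotimes_{C}e_{i_C}(p_C)\Big),\tag{1.3}$$
with one index $i_C$ for each cut $C$, used on both of its sides.

### 1.3 New results

**Theorem 1.** *Let $\gamma\in(0,2)$ and $\mu>0$, and assume (1.1). Then*
$$\Big\langle\prod_iV_{\alpha_i}(x_i)\prod_jV_{\beta_j}(s_j)\Big\rangle_{\Sigma,g}=C_{\rm gl}\int_{\mathbb R_+^{L+L^+}}\Big(\prod_{\mathcal P}C_{\mathcal P}\Big)\,\mathcal F_{\Sigma^\#}(\mathbf p,\mathbf p,\mathbf p^+)\,\frac{d\mathbf p\,d\mathbf p^+}{(2\pi)^L(4\pi)^{L^+}},$$
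*and the integral converges absolutely. Here $C_{\rm gl}=2\pi(\sqrt2\pi)^{-L}(2\pi)^{-3L^+/4}$, and $\mathcal F_{\Sigma^\#}$ is the block of the double of $\Sigma$. A cut with parameter $p$ enters $C_{\mathcal P}$ with weight $Q+ip$ on its incoming side and $Q-ip$ on its outgoing side.*

The main ingredient concerns the Hilbert space $\mathcal H^+$ of the half-circle. Let $\boldsymbol\mu=(\mu,\mu^{\rm L},\mu^{\rm R})$ be the cosmological constants in the bulk and on the two sides of a half-annulus $a$. Let $\mathsf A_a$ be its amplitude and $H$ the boundary Hamiltonian.

**Theorem 2.** *For every $\gamma\in(0,2)$ and every nonzero $\boldsymbol\mu\in[0,\infty)^3$ there is a unitary operator*
$$W:\int_{\mathbb R_+}^\oplus\overline{M_p}\,\frac{dp}{4\pi}\longrightarrow\mathcal H^+$$
*such that $W^*HW=L_0$ and, for every half-annulus $a$, the operator $W^*\mathsf A_aW$ is independent of $\boldsymbol\mu$.*

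**Theorem 3.** *For any closed surface cut into building blocks satisfying (1.1), the series (1.3) converges absolutely and locally uniformly on $[0,\infty)^{\#\mathrm{cuts}}$. In particular, the block in Theorem 1 is defined everywhere and is continuous.*

**Method.** We do not construct Virasoro generators from the singular potential. Using only the Feynman–Kac semigroup, we show that $H$ is absolutely continuous with finite multiplicity, and we construct the primary states. The matrix elements of half-annuli between primary states are independent of $\boldsymbol\mu$. This gives an intertwining isometry from the theory with $\mu=0$, which [GRW2] treats for all $\gamma$. Finite multiplicity forces this isometry to be onto. Theorem 3 follows from an $L^2$ bound and Markov's inequality for polynomials.

## 2. Quoted results

The Hilbert space of a circle or half-circle is $\mathcal H=L^2(dc\otimes P)$, where $c$ is the zero mode and $P$ is the Gaussian law of the other modes $\varphi$. Put $c_-=\max(-c,0)$ and $\mathcal H_\epsilon=e^{\epsilon c_-}\mathcal H$.

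The amplitude $\mathcal A_X\ge0$ of an admissible surface $X$ is a function of the fields on its Dirichlet (cut) components. We also regard it as a multilinear form.

### 2.1 Amplitudes

The following facts hold for all $\gamma\in(0,2)$; see [GRW1] and [GRW2, §4].

**(A1) Gluing.** The amplitude of a glued surface is the integral of the product of the amplitudes over the common fields, times a constant. The constant is $(\sqrt2\pi)^{-1}$ per circle and $(2\pi)^{-3/4}$ per half-circle, with a further factor $2\pi$ if no Dirichlet boundary remains.

For an annulus or half-annulus $a$, with one incoming and one outgoing end, let $\mathsf A_a$ be the operator with kernel $(\sqrt2\pi)^{-1}\mathcal A_a$ or $(2\pi)^{-3/4}\mathcal A_a$ respectively. Then $\mathsf A_a\mathsf A_b=\mathsf A_{ab}$.

**(A2) Covariance.** Amplitudes are invariant under isometries. A conformal change between admissible metrics multiplies them by an explicit Weyl factor, independent of the cosmological constants. Since their definition does not use the orientation, $\mathsf A_a^*=\mathsf A_{a^*}$, where $a^*$ is $a$ with the opposite complex structure.

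**(A3) Square integrability.** If $\mu>0$ and $\mathsf s(X)>0$, then $\mathcal A_X\in L^2$.

**(A4) Feynman–Kac formula.** Let $\phi_s=c+B_{2s}+\varphi_s$, where $B$ is a Brownian motion and
$$\varphi_s(\theta)=\sum_{n\ge1}\sqrt{2/n}\,x_n(s)\cos n\theta.$$
The $x_n$ are stationary Ornstein–Uhlenbeck processes with covariances $e^{-n|s-s'|}$, independent of each other and of $B$. Put $\Gamma_t=\Gamma^1_t+\Gamma^2_t$, where
$$\Gamma^1_t=\mu\int_0^t\!\!\int_0^\pi e^{\gamma(c+B_{2s})}:\!e^{\gamma\varphi_s(\theta)}\!:(2\sin\theta)^{-\gamma^2/2}\,d\theta\,ds,$$
$$\Gamma^2_t=\int_0^te^{\frac\gamma2(c+B_{2s})}\big(\mu^{\rm R}:\!e^{\frac\gamma2\varphi_s(0)}\!:+\,\mu^{\rm L}:\!e^{\frac\gamma2\varphi_s(\pi)}\!:\big)\,ds.$$
The round half-annulus of length $t$ has $\mathsf A=e^{c_Lt/24}S_t$, where
$$S_tF(c,\varphi)=e^{-Q^2t/4}\,\mathbb E\big[F(\phi_t)e^{-\Gamma_t}\mid\varphi_0=\varphi\big].$$

This is [GRW2, Prop. 7.8], and it needs no restriction on $\gamma$. For $\boldsymbol\mu=0$ it is a Gaussian identity. The potential multiplies both kernels by the conditional expectation of $e^{-\Gamma_t}$ given $(\phi_0,\phi_t)$.

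For $\boldsymbol\mu=0$ we write $S^0_t=e^{-tH^0}$, with $H^0=-\partial_c^2+Q^2/4+\mathbf P$. The operator $\mathbf P$ has eigenvalues $n\ge0$ with multiplicity $\mathsf p(n)$, the number of partitions of $n$. On the circle, $S_t$ denotes the analogous semigroup of [GKRV1].

**(A5) Primary states.** Fix an admissible metric on the disc or half-disc that equals $|dz|^2$ near $0$. With an insertion of weight $\lambda<Q$ at $0$, the amplitude is $Z\Psi_\lambda$, where $Z$ is independent of $\lambda$ and $\boldsymbol\mu$. For the half-disc,
$$\Psi_{Q-\kappa}(c,\varphi)=e^{-\kappa c/2}\,\mathbb E\big[e^{-\Gamma_\infty^{(\kappa)}}\mid\varphi_0=\varphi\big],$$
where $\Gamma^{(\kappa)}$ is $\Gamma$ with $B_{2s}$ replaced by $B_{2s}-\kappa s$. By (A1) and (A2),
$$\mathcal A_{\mathcal P}\Big(\bigotimes_j\Psi_{\lambda_j}\Big)=C_{\mathcal P}(\boldsymbol\lambda)$$
for real $\lambda_j<Q$ close to $Q$ [GRW2, proof of Lemma 10.1].

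### 2.2 Frames

We treat both kinds of cut together.

- For a half-circle, put $V_p=M_p$, $dm=dp/4\pi$ and $\mathsf h=L_0$. Vector fields have real coefficients.
- For a circle, put $V_p=M_p\otimes M_p$, $dm=dp/2\pi$ and $\mathsf h=L_0+\tilde L_0$. On $V_p$, the symbol $L(v)$ means $\sum(v_nL_n+\bar v_n\tilde L_n)$.

Let $\mathcal K=\int^\oplus_{\mathbb R_+}\overline{V_p}\,dm$. Let $\mathcal K_0$ be the span of the PBW vectors with coefficients in $C_c^\infty(\mathbb R_+\setminus\mathcal E)$. Here $\mathcal E$ is a closed countable set containing $0$, which we enlarge when necessary. The space $\mathcal K_0$ is dense in $\mathcal K$.

Let $v$ be meromorphic near $\overline{\mathbb D}$, with a pole at most at $0$. A *deformation along $v$* is the family $a_s$ of (half-)annuli with outer parametrisation the identity and inner parametrisation $r\exp(sv)$, where $0<r<1$. They carry smoothly varying admissible metrics $g_s$, with $g_0=|dz|^2/|z|^2$. Put
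$$\sigma=c_L\big(\tfrac1{24}v_0+\partial_s|_{0}\,S^0_{\rm L}(a_s,g_s,g_0)\big),$$
where $S^0_{\rm L}$ is the Weyl anomaly functional. For circles, replace $\frac1{24}v_0$ by $\frac1{12}\operatorname{Re}v_0$.

A *frame of sign $\pm$* is a bounded operator $W:\mathcal K\to\mathcal H$ with the following properties.

- **(F1)** $WW^*=1$ and $S_tW=We^{-t\mathsf h}$.
- **(F2)** $W(u\mathsf v)=\int u(p)\Psi_{Q\pm ip}\,dm(p)$ for $u\mathsf v\in\mathcal K_0$. Here $\Psi_\lambda$ is continued analytically from real $\lambda<Q$.
- **(F3)** For every deformation and every $\xi\in\mathcal K_0$, we have $\partial_s|_0\,\mathsf A_{a_s}W\xi=\mathsf A_{a_0}W(L(v)-\sigma)\xi$ in $\mathcal H$.

**(B)** *For every $\gamma\in(0,2)$, a frame of sign $+$ exists for the circle with $\mu>0$, and for the half-circle with $\boldsymbol\mu=(0,1,1)$.*

This restates [GRW2, Props. 8.1, 8.2, 7.14] and [BGKR, Thm. 4.32]. The spectral theory for the circle is from [GKRV1, BGKRV]. Define $W$ by integrating against the descendant states constructed there. Their Plancherel formula says that $W^*$ is an isometry, and their eigenvalue equation gives the rest of (F1). In particular $W\xi$ lies in the domain of the Hamiltonian.

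Their Virasoro generators are bounded from the weighted form domain to its weighted dual, so they commute with the $p$-integral. They act on descendants as in $V_p$. The quoted formula for the derivative of annulus amplitudes is therefore (F3).

We use the boundary spectral theory of [GRW2] only through (B), hence only with $\mu=0$.

## 3. Kernel estimates

**Lemma 4.** *Each $\mathsf A_a$ is bounded on $\mathcal H$, $\mathcal H_\epsilon$ and $e^{\epsilon|c|}\mathcal H$. If $\mu>0$ and $X$ is connected, with $b$ Dirichlet components and $0<b\epsilon<\mathsf s(X)$, then $\mathcal A_X$ is a bounded functional on $\bigotimes\mathcal H_\epsilon$.*

*Proof.* Bound the exponential of the potential by $1$ and compute the Gaussian expectation in the definition of $\mathcal A_X$. This gives
$$\mathcal A_X(\phi)\le C\exp\big(-\tfrac12(\phi,(\mathbf D_X-\mathbf D)\phi)+\ell(\phi)\big).$$
Here $\mathbf D_X$ is the Dirichlet-to-Neumann map, $\mathbf D$ is the Fourier multiplier $|n|$, and $\mathbf D_X-\mathbf D$ is smoothing [GRW1, §5.2]. The linear form $\ell$ is a pairing with smooth functions, since the curvature and the insertions stay away from the Dirichlet boundary. By Gauss–Bonnet, $\ell(1)=\mathsf s(X)$.

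The bound thus has the form $e^{\mathsf s(X)c_1}G(y,\boldsymbol\varphi)$, with $y=(c_j-c_1)_{j>1}$. The Gaussian reference measure has quadratic form $(\phi,\mathbf D\phi)$. Multiplying by $G^2$ changes this form, by a trace class perturbation, into the Dirichlet energy $(\phi,\mathbf D_X\phi)$. That energy is strictly positive modulo constants. Hence $G^2\,dy\,dP$ is a finite Gaussian measure, and $e^{R|y|}G\in L^2$ for every $R$.

For a (half-)annulus $\mathsf s=0$, so the first claim follows from Young's inequality. For the second we need $e^{\epsilon\sum(c_j)_-}\mathcal A_X\in L^2$. Where all $c_j>0$, this is (A3). Elsewhere $c_1\le|y|$ and $\sum(c_j)_-\le b((c_1)_-+|y|)$, so the Gaussian bound suffices. ∎

Until the end of §6 we work on $\mathcal H^+$ with $\boldsymbol\mu\ne0$. Put $J=\mathbf 1_{c<0}$, $\bar J=1-J$ and $w=e^{-\epsilon|c|}$.

**Lemma 5.** *For each $t>0$ and all small $\epsilon>0$, the operators $w^{-1}(S_t-JS^0_tJ)w^{-1}$, $w^{-1}JS_t^0\bar Jw^{-1}$ and $wS^0_t$ are Hilbert–Schmidt.*

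*Proof.* **Step 1: a fractional moment** (compare [HRV]). Fix $\eta\in(\frac12,\min(1,2/\gamma^2))$. This interval is nonempty because $\gamma<2$.

Take a square of side $r$ in $[0,t]\times[0,\pi]$, at distance comparable to $r$ from $\{\theta=0\}\cup\{\theta=\pi\}$. Let $M$ be its mass for the measure $:\!e^{\gamma\varphi}\!:(2\sin\theta)^{-\gamma^2/2}d\theta\,ds$, and let $Y$ be the average of $\varphi$ over it. The variance of $Y$, and its covariance with the field at any point of the square, equal $2\log(1/r)+O(1)$. By Hölder's inequality and Girsanov's theorem,
$$\mathbb EM^\eta\le\big(\mathbb E[Me^{-\gamma(1-\eta)Y}]\big)^\eta\big(\mathbb Ee^{\gamma\eta Y}\big)^{1-\eta}\le Cr^{\gamma Q\eta-\gamma^2\eta^2}.$$
The exponent equals $1+(2\eta-1)(1-\gamma^2\eta/2)>1$. There are $O(1/r)$ Whitney squares of each dyadic size $r$, so by subadditivity the total mass has a finite moment of order $\eta$.

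The boundary chaos has finite mean, and the supremum of $|B|$ on $[0,2t]$ has all exponential moments. Also, the chaos mass of a ball or interval has all negative moments [RV]. Use $1-e^{-x}\le x^\eta$ for $c<0$ and $e^{-x}\le1/x$ for $c\ge0$. We obtain, for some $\delta>0$,
$$\mathbb E\big|e^{-\Gamma_t}-\mathbf 1_{c<0}\big|\le Ce^{-\delta|c|}.\tag{3.1}$$

**Step 2: the kernel.** Let $\rho(y,\varphi,\varphi')$ be the density of $(B_{2t},\varphi_0,\varphi_t)$ with respect to $dy\,dP\,dP$. It is a Gaussian in $y$ times a product of Mehler kernels with correlations $\varrho=e^{-nt}$. For $q\varrho<1$, the $(1+q)$-th power of such a kernel has integral
$$(1-\varrho^2)^{-q/2}(1-q^2\varrho^2)^{-1/2}.$$
Hence, for $1<q<e^t$, we have $\int e^{R|y|}\rho^{1+q}<\infty$ for every $R$. The same holds for $q=1$.

The kernel of $S_t-JS_t^0$ at $(c,\varphi;c+y,\varphi')$ is $e^{-Q^2t/4}\rho\,d_c$. Here $d_c\in[-1,1]$ is the conditional expectation of $e^{-\Gamma_t}-\mathbf 1_{c<0}$ given $(B_{2t},\varphi_0,\varphi_t)$. By Hölder's inequality and (3.1),
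$$\int e^{|y|}\rho^2d_c^2\le\Big(\int e^{q|y|}\rho^{1+q}\Big)^{1/q}\Big(\int\rho|d_c|\Big)^{1-1/q}\le Ce^{-\delta(1-1/q)|c|}.$$
So $w^{-1}(S_t-JS_t^0)w^{-1}$ is Hilbert–Schmidt for small $\epsilon$.

On the support of the kernel of $JS_t^0\bar J$ we have $|c|+|c+y|=|y|$. This gives the second claim, and then the first. The third follows from $\rho\in L^2$. ∎

It follows that, for all $t,\epsilon>0$,
$$S_t:\mathcal H\to\mathcal H_\epsilon\ \text{ is Hilbert–Schmidt.}\tag{3.2}$$
The same proof gives (3.2) on the circle, where the chaos has finite mean.

Put $T=S_1$ and $T^0=S^0_1$, and let $\iota$ be the reflection $c\mapsto-c$. On $\mathcal H^+\oplus\mathcal H^+$, the map $\Xi(F,G)=(JF+\bar JG,\bar JF+JG)$ is a unitary involution commuting with $w$. Lemma 5 gives
$$\widehat T:=\Xi\,(T\oplus\iota T\iota)\,\Xi=T_0+wKw,\qquad T_0=T^0\oplus0,\tag{3.3}$$
with $K$ Hilbert–Schmidt.

## 4. The spectrum

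**Proposition 6.** *We have $S_t=e^{-tH}$ for a self-adjoint operator $H\ge Q^2/4$. Its spectrum is purely absolutely continuous, with multiplicity $\sum_{n<E-Q^2/4}\mathsf p(n)$ at almost every energy $E$.*

Monotonicity in the zero mode was used in [GKRV1] to exclude eigenvalues. Here we apply it to $H^{-1}$.

*Proof.* **Step 1: monotonicity and convexity.** For $l=(l_1,l_2)\in[0,\infty)^2$, define $S_t^l$ by replacing $\Gamma$ with $l_1\Gamma^1+l_2\Gamma^2$.

Each $\Gamma_t^i$ is an iterated almost sure limit of integrals $\int_0^tU_i(\phi_s)\,ds$ with $U_i\ge0$ bounded. To see this, keep only $n$ Fourier modes in the Wick exponentials, restrict $\theta$ to $[\delta,\pi-\delta]$ in $\Gamma^1$, and truncate the resulting potential at height $N$. Let $N\to\infty$, then $n\to\infty$, then $\delta\to0$. The first and last limits are monotone. The second is convergence of the chaos martingale, conditionally on $B$.

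By dominated convergence, $S_t^l$ is the corresponding strong limit of $e^{-t(H^0+l_1U_1+l_2U_2)}$. So it is a self-adjoint semigroup of norm at most $e^{-Q^2t/4}$. Since $\Gamma_t\to0$ as $t\to0$, it is weakly continuous, hence strongly continuous.

Let $R(l)=\int_0^\infty S_t^l\,dt$ be the inverse of its generator. For bounded potentials, $\langle u,R(l)u\rangle$ is the supremum over $F$ of
$$2\operatorname{Re}\langle u,F\rangle-\langle F,(H^0+l_1U_1+l_2U_2)F\rangle.$$
It is therefore convex and nonincreasing in $l$. Both properties pass to the limit.

In particular $R:=R(1,1)\le(H^0)^{-1}$. So the range of $R$ lies in the form domain of $H^0$, and $\partial_cR$ is bounded.

**Step 2: absolute continuity.** Let $u\ne0$ lie in the domain of $\partial_c$, and put $f(l)=\langle u,R(l,l)u\rangle$. This function is convex and $f(1)>0$. Also $f(l)\to0$ as $l\to\infty$, because $\Gamma_t>0$ almost surely. Hence its right derivative satisfies $f'_+(1)<0$.

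Let $\tau_y=e^{y\partial_c}$. Then $\tau_yR\tau_{-y}=R(e^{\gamma y},e^{\gamma y/2})$. So for $y\ge0$,
$$\langle\tau_{-y}u,R\tau_{-y}u\rangle\le f(e^{\gamma y/2}),$$
with equality at $y=0$. Differentiating at $0$ gives $\operatorname{Re}\langle\partial_cu,Ru\rangle>0$.

The operator $D=-iR\partial_cR$ is bounded and self-adjoint. For $F\ne0$ and $u=RF$,
$$\langle F,i[R,D]F\rangle=2\operatorname{Re}\langle\partial_cu,Ru\rangle>0.$$
The Putnam–Kato theorem [RS, Thm. XIII.28] states that if $R,D$ are bounded and self-adjoint and $i[R,D]$ is nonnegative and injective, then $R$ is purely absolutely continuous. So $H=R^{-1}$ is too.

**Step 3: multiplicity.** By (3.3) and Lemma 5,
$$\widehat T^2-T_0^2=T_0wKw+wKwT_0+(wKw)^2$$
is trace class. By the Kato–Rosenblum theorem [RS, Thm. XI.8], the absolutely continuous parts of $\widehat T^2$ and $T_0^2$ are unitarily equivalent. Hence $H\oplus H\cong H^0$. The multiplicity of $H^0$ at $E$ is $2\sum_{n<E-Q^2/4}\mathsf p(n)$. ∎

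We will use the following general fact.

**(M)** *An isometry that intertwines two absolutely continuous self-adjoint semigroups, with the same finite multiplicity function, is unitary.*

Indeed, the orthogonal complement of its range is a reducing subspace. It is absolutely continuous and has multiplicity zero almost everywhere, so it is zero.

## 5. Primary states

**Proposition 7.** *For small $\epsilon$, the map $p\mapsto\Psi_{Q+ip}$, defined for $p\in i(0,\epsilon)$, extends holomorphically with values in $\mathcal H_\epsilon$ to a connected open set containing $\mathbb R\setminus\mathcal E$. Here $\mathcal E$ is closed and countable. The formula*
$$W_0u=\int u(p)\Psi_{Q+ip}\,dm(p),\qquad u\in C_c^\infty(\mathbb R_+\setminus\mathcal E),$$
*extends to an isometry $W_0:L^2(\mathbb R_+,m)\to\mathcal H^+$.*

*Proof.* Put $\chi_p=e^{ipc/2}$ and $z(p)=e^{-\Delta(p)}$, so that $T^0\chi_p=z(p)\chi_p$. The vector $w\chi_p\in\mathcal H^+$ is holomorphic for $|\operatorname{Im}p|<2\epsilon$. By Lemma 5, so is $w^{-1}r_p$, where
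$$r_p:=(T-z(p))J\chi_p=(T-JT^0J)J\chi_p-JT^0\bar J\chi_p.$$

**Step 1: the resolvent.** Call $e^{-Q^2/4-n}$, $n\ge0$, the thresholds. Let $z_0>0$ not be a threshold. On the $n$-th eigenspace of $\mathbf P$,
$$w(T^0-z)^{-1}w=\int_{\mathbb R}\frac{(w\chi_{-p},\,\cdot\,)\,w\chi_p}{e^{-n}z(p)-z}\,\frac{dp}{4\pi},$$
where the pairing is bilinear in the variable $c$. At $z=z_0$ the denominator vanishes for finitely many $n$, each time at two simple real roots. Away from these roots the multiplier is uniformly bounded.

Deforming the contour near the roots continues $G_0(z)=w(T_0-z)^{-1}w$ holomorphically from the lower half-plane across $z_0$. By (3.3),
$$w(\widehat T-z)^{-1}w=(1+G_0(z)K)^{-1}G_0(z).$$
By the analytic Fredholm theorem, $w(T-z)^{-1}w$ continues meromorphically from the lower half-plane across $(0,\infty)$ minus the thresholds. The same holds from the upper half-plane. Let $\mathcal E$ be the set of real $p$ for which $z(p)$ is a threshold or a pole.

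**Step 2: eigenfunctions.** On the connected set
$$\mathcal O=\{0<\operatorname{Im}p<\epsilon,\ |\operatorname{Im}p^2|<4\pi\},$$
the number $z(p)$ lies outside $[0,e^{-Q^2/4}]$. Following the Poisson construction of [GKRV1], put
$$\Phi_p=J\chi_p-(T-z(p))^{-1}r_p.$$
Then $T\Phi_p=z(p)\Phi_p$. By Step 1, $\Phi_p\in w^{-1}\mathcal H^+$ continues holomorphically across $\mathbb R\setminus\mathcal E$. By Lemma 5, $T$ maps $w^{-1}\mathcal H^+$ boundedly into $\mathcal H_\epsilon$. So $\Phi_p$ is holomorphic with values in $\mathcal H_\epsilon$.

Let $p=i\kappa$ with $0<\kappa<\epsilon$. Then $\chi_p-\Phi_p\in\mathcal H^+$ and $z(p)>\|T\|$, so
$$z(p)^{-n}T^n\chi_p-\Phi_p\to0\quad\text{in }\mathcal H^+.$$
By Girsanov's theorem,
$$z(p)^{-n}T^n\chi_p=e^{-\kappa c/2}\,\mathbb E\big[e^{-\Gamma_n^{(\kappa)}}\mid\varphi_0\big],$$
which decreases to $\Psi_{Q-\kappa}$. Hence $\Phi_p$ is the required continuation.

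**Step 3: isometry.** We use Cook's method. Put $F_s=\int u(p)e^{-isz(p)}\chi_p\,dm$, so that $\|F_s\|=\|u\|_{L^2(m)}$. Since $z'<0$ on the support of $u$, integration by parts gives $|F_s(c)|\le C/(c+s)$ for $c,s>0$. Thus $\|JF_s\|\to\|u\|$ as $s\to+\infty$.

Next,
$$\frac d{ds}e^{isT}JF_s=ie^{isT}\int u(p)e^{-isz(p)}r_p\,dm.$$
Two integrations by parts show that this has norm $O(s^{-2})$. So $e^{isT}JF_s$ converges in $\mathcal H^+$ to a vector of norm $\|u\|$. By Abel summation that vector is
$$JF_0-\lim_{\eta\downarrow0}\int u(p)\,(T-z(p)+i\eta)^{-1}r_p\,dm.$$
When $p\in\mathcal O$ approaches a positive real number, $z(p)$ approaches the real axis from below. So by Step 1 this expression equals $\int u\,\Phi_p\,dm$ in $w^{-1}\mathcal H^+$. ∎

## 6. Proof of Theorem 2

**Lemma 8.** *For every half-annulus $a$, the operator $W_0^*\mathsf A_aW_0$ is independent of $\boldsymbol\mu$.*

*Proof.* Let $h$ be univalent near $\overline{\mathbb D}$, with real coefficients, $h(0)=0$, $h'(0)>0$, and $h(\overline{\mathbb D})$ inside the open disc. Let $b=\mathbb D^+\setminus h(\mathbb D^+)$, parametrised by the identity and $h$, with any admissible metric.

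Gluing a half-disc into $b$ gives a half-disc again. By (A1), (A2) and (A5), for real $\lambda<Q$,
$$\mathsf A_b\Psi_\lambda=k_b\,h'(0)^{\Delta_\lambda}\Psi_\lambda,$$
where $k_b>0$ is independent of $\lambda$ and $\boldsymbol\mu$. By Lemma 4 and Proposition 7 this identity continues analytically. Writing $\Delta$ for multiplication by $\Delta(p)$, we get
$$\mathsf A_bW_0=k_bW_0\,h'(0)^{\Delta}.\tag{6.1}$$

Now glue a half-disc to the incoming end of $a$ and a mirror half-disc to its outgoing end. Uniformise the result onto the closed upper half-plane, sending the two centres to $0$ and $\infty$. Let $\psi_1$ (holomorphic) and $\psi_2$ (antiholomorphic) be the embeddings of the two half-discs. For small $r>0$, the maps
$$h_1(z)=\psi_1^{-1}(rz),\qquad h_2(z)=\psi_2^{-1}\big(1/(r\bar z)\big)$$
extend by reflection to maps of the above type. Let $b_1,b_2$ be the associated half-annuli.

By construction, $b_2^*ab_1$ is conformally the round half-annulus $\{r\le|z|\le1/r\}$ with its standard parametrisations. This is the case $h(z)=r^2z$ of (6.1). Hence
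$$k_{b_1}k_{b_2}\;h_2'(0)^{\Delta}\,\big(W_0^*\mathsf A_aW_0\big)\,h_1'(0)^{\Delta}=k\,r^{2\Delta},$$
with $k$ independent of $\boldsymbol\mu$. The operators $h_i'(0)^\Delta$ are injective with dense range, so this determines $W_0^*\mathsf A_aW_0$. ∎

*Proof of Theorem 2.* Primes denote the theory with the same $\gamma$ and $\boldsymbol\mu'=(0,1,1)$. Let $W'$ be its frame from (B). By (F2) and uniqueness of analytic continuation, $W'(u\mathsf v)=W_0'u$.

Let $\mathcal C$ be the closed span of all vectors $\mathsf A'_aW_0'u$. It is invariant under every $\mathsf A_a'$. It contains $W_0'u=\lim_{t\to0}S_t'W_0'u$.

Suppose $\xi\in\mathcal K_0$ and $W'\xi\in\mathcal C$. By (F3) with $v=z^{1-n}\partial_z$, we have $S'_tW'L_{-n}\xi\in\mathcal C$ for every $t>0$. Hence $W'L_{-n}\xi\in\mathcal C$. By induction $W'\mathcal K_0\subset\mathcal C$, so $\mathcal C=\mathcal H^+$.

Since $\mathsf A_b^*\mathsf A_a=\mathsf A_{b^*a}$, Lemma 8 gives
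$$\langle\mathsf A_aW_0u,\mathsf A_bW_0\tilde u\rangle=\langle\mathsf A'_aW'_0u,\mathsf A'_bW'_0\tilde u\rangle.$$
So $\mathsf A'_aW_0'u\mapsto\mathsf A_aW_0u$ extends to a linear isometry $\mathcal U$ defined on all of $\mathcal H^+$. It satisfies
$$\mathcal U\mathsf A_a'=\mathsf A_a\,\mathcal U,\qquad\mathcal UW_0'=W_0.$$

Proposition 6 applies to both theories, so $\mathcal U$ is unitary by (M). The operator $L_0$ on $\mathcal K$ has the same multiplicity function, so the isometry $W'^*$ is unitary as well. Put $W=\mathcal UW'$. Then $W^*HW=L_0$ and $W^*\mathsf A_aW=W'^*\mathsf A'_aW'$. ∎

The two relations satisfied by $\mathcal U$ transport (F1)–(F3) from $W'$ to $W$. So **$W$ is a frame of sign $+$, for every $\gamma\in(0,2)$ and every $\boldsymbol\mu\neq0$.**

## 7. Proof of Theorem 1

Now $\mu>0$. Fix $\epsilon$ small enough that Lemma 4 applies to every building block and Proposition 7 applies at every half-circle cut.

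### 7.1 Pointwise eigenfunctions

A block may be glued to itself, which forces two of its spectral parameters to coincide. We therefore need identities that hold on a product of sets of full measure, and not merely almost everywhere.

Let $W$ be a frame. By (3.2), $We^{-t\mathsf h/2}=S_{t/2}W$ is Hilbert–Schmidt from $\mathcal K$ to $\mathcal H_\epsilon$. So there are linear maps $\Theta_p:V_p\to\mathcal H_\epsilon$ such that $W\xi=\int\Theta_p\xi(p)\,dm$ for $\xi\in\mathcal K_0$, and
$$\sum_i\int e^{-t\mathsf h_i(p)}\|\Theta_pe_i\|^2_{\mathcal H_\epsilon}\,dm<\infty\qquad(t>0).$$
Here $\mathsf he_i=\mathsf h_i(p)e_i$, and for circles $(e_i)$ is the product basis.

Since $WW^*=1$, the kernel of $S_t$ is
$$\sum_i\int e^{-t\mathsf h_i(p)}\,\Theta_pe_i\otimes\overline{\Theta_pe_i}\;dm(p).\tag{7.1}$$
This converges absolutely in $\mathcal H_\epsilon\otimes\mathcal H_\epsilon$.

Call $p\notin\mathcal E$ *good* if it is a Lebesgue point of $p\mapsto\Theta_p\xi$ for every PBW vector $\xi$. Almost every $p$ is good. At good points, (F1) and (F2) give
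$$S_t\Theta_p=\Theta_pe^{-t\mathsf h},\qquad\Theta_p\mathsf v=\Psi_{Q\pm ip}.$$

### 7.2 Ward identities

The space $\bigotimes_jV_{p_j}$, taken over the cuts of $\mathcal P$, is the tensor product of the Verma modules attached to the holes of $\mathcal P^\#$. Let $\omega_{\mathcal P}$ be the functional $\omega$ of $\mathcal P^\#$, or the product of the two such functionals if $\mathcal P^\#$ is disconnected.

**Proposition 9.** *Let all cuts of $\mathcal P$ be incoming, and choose a frame $W_j$ of either sign on each. For all good $p_j$ and all $\xi_j\in V_{p_j}$,*
$$\mathcal A_{\mathcal P}\Big(\bigotimes_j\Theta_{p_j}\xi_j\Big)=C_{\mathcal P}\big((Q\pm ip_j)_j\big)\;\omega_{\mathcal P}\Big(\bigotimes_j\xi_j\Big).$$

*Proof.* We use the deformation argument of [GRW2, Prop. 9.4], with (F3) as its analytic input. Realise $\mathcal P$ as a sphere or half-plane with holes given by maps $\psi_j$.

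Let $v$ be a vector field as in (1.2) on the filled double, invariant under its antiholomorphic involution. Let $f_s$ be the flow of $v$. It fixes the marked points and preserves the Neumann boundary.

Let $\mathcal P'$ be $\mathcal P$ with thin round collars removed at the cuts. For small $s$, the surface $f_s(\mathcal P)$ is $\mathcal P'$ glued to deformations $a_{j,s}$ of the collars along $\psi_j^*v$. Give it a smooth family of admissible metrics, equal to $g$ on $\mathcal P'$ and at $s=0$. Since $f_s(\mathcal P)$ is conformally equivalent to $\mathcal P$, (A1) and (A2) give
$$\mathcal A_{\mathcal P'}\circ\bigotimes_j\mathsf A_{a_{j,s}}=e^{k(s)}\mathcal A_{\mathcal P},$$
where $e^{k(s)}$ is the Weyl factor.

The functional $\mathcal A_{\mathcal P'}$ is bounded by (A3). Differentiating with (F3), we get on $\bigotimes\mathcal K_0$
$$\mathcal A_{\mathcal P}\circ\Big(\bigotimes_jW_j\Big)\circ\Big(\sum_jL^{(j)}(\psi_j^*v)-\sum_j\sigma_j-k'(0)\Big)=0.\tag{7.2}$$
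The scalar $\sum_j\sigma_j+k'(0)$ equals $\Lambda(v)$. This is the computation of the Weyl factor in the proof of [GRW2, Prop. 9.4], combined with the Stokes identity [GRW2, Lemma 9.2] on the double. Both are geometric identities that do not involve the potential.

Apply (7.2) to PBW vectors multiplied by approximate identities at the good points $p_j$, one in each slot. The Virasoro action has polynomial coefficients in $p$, and $\mathcal A_{\mathcal P}$ is continuous on $\bigotimes\mathcal H_\epsilon$. In the limit, $\mathcal A_{\mathcal P}\circ\bigotimes\Theta_{p_j}$ satisfies (1.2) on the double for invariant $v$.

Equation (1.2) is complex linear in $v$, and the invariant fields span all the fields allowed there. So (1.2) holds for every $v$, and by uniqueness
$$\mathcal A_{\mathcal P}\circ\bigotimes_j\Theta_{p_j}=\mathcal A_{\mathcal P}\Big(\bigotimes_j\Psi_{Q\pm ip_j}\Big)\,\omega_{\mathcal P}.$$

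The prefactor is holomorphic in the weights by Lemma 4, Proposition 7 and, for circles, [GRW2, Prop. 8.1]. By (A5) it is the continuation of $C_{\mathcal P}$. ∎

### 7.3 Outgoing cuts

An outgoing cut becomes incoming after reparametrisation by $o$, where $o(z)=\bar z$ on the circle and $o(z)=-\bar z$ on the half-circle. Put $\mathbf RF(\phi)=\overline{F(\phi\circ o)}$.

Let $\mathbf c$ be the conjugation of $V_p$ that fixes the PBW basis. Let $\varepsilon=1$ for circles and $\varepsilon=(-1)^{\rm level}$ for half-circles.

If $W$ is a frame of sign $+$, then $\check W=\mathbf RW\mathbf c\,\varepsilon$ is a frame of sign $-$, with $\mu^{\rm L}$ and $\mu^{\rm R}$ exchanged. We check the three properties.

- By (A2), $\mathbf R$ conjugates $\mathsf A_a$ to the amplitude of the mirror image of $a$. This gives (F1).
- For real $\lambda$, reflection symmetry gives $\mathbf R\Psi_\lambda=\Psi_\lambda$, with the two constants exchanged. Analytic continuation gives $\mathbf R\Psi_{Q+ip}=\Psi_{Q-ip}$, which is (F2).
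- The mirror image of $v$ has coefficients $\check v_n=\bar v_n$ on the circle and $\check v_n=(-1)^nv_n$ on the half-circle. In both cases $L(\check v)\,\mathbf c\,\varepsilon=\mathbf c\,\varepsilon\,L(v)$, and the real number $\sigma$ is unchanged. This gives (F3).

Thus inserting $\overline{\Theta_pe_i}$ at an outgoing cut is the same as inserting $\check\Theta_p(\varepsilon e_i)$ after reparametrisation.

At a half-circle, the new coordinate is related to the coordinate on the other side by $z\mapsto-1/z$, whereas (1.3) uses $z\mapsto1/z$. By (1.2), replacing $\psi(z)$ by $\psi(-z)$ replaces $\omega$ by $\omega\circ\varepsilon$. So the factor $\varepsilon$ exactly converts to the convention of (1.3).

### 7.4 Assembly

Remove a thin round collar from the incoming side of each cut $C$, and call the remaining pieces $\mathcal P'$. By (A1), the correlation function is $C_{\rm gl}$ times the value of $\bigotimes\mathcal A_{\mathcal P'}$ on the tensor product of the kernels of the collar operators.

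Each collar operator is a multiple of some $S_t$. Insert (7.1) for its kernel. By Lemma 4, the sums and integrals can be taken outside, and they converge absolutely.

Use $e^{-t\mathsf h_i}\Theta_pe_i=S_t\Theta_pe_i$ to glue each collar back. The correlation function becomes
$$C_{\rm gl}\int\sum_{(i_C)}\prod_{\mathcal P}\mathcal A_{\mathcal P}\Big(\bigotimes_{C\ \rm incoming}\Theta_{p_C}e_{i_C}\ \otimes\bigotimes_{C\ \rm outgoing}\overline{\Theta_{p_C}e_{i_C}}\Big)\prod_Cdm(p_C).$$

For almost every $(p_C)$, all the $p_C$ are good. By Proposition 9 and §7.3, the integrand is then $\prod_{\mathcal P}C_{\mathcal P}$ times the series (1.3) for $\Sigma^\#$. A cutting circle and its mirror image carry the same parameter, because $V_p=M_p\otimes M_p$. This proves Theorem 1. ∎

## 8. Proof of Theorem 3

Let $\mathcal P$ be a building block without Neumann boundary. Suppose it satisfies (1.1) and has $b$ holes, all parametrised as incoming. For $\mathbf n\in\mathbb N^b$, let $N_{\mathbf n}(\mathbf p)$ be the squared norm of $\omega$ on the level-$\mathbf n$ subspace of $\bigotimes_kM_{p_k}$.

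We claim that there is $t>0$ such that, for every $R\ge1$,
$$\max_{[0,R]^b}N_{\mathbf n}\le C_R\,e^{-t|\mathbf n|}.\tag{8.1}$$

**Step 1: an integral bound.** Take $\mu=1$ and remove collars of length $t$ from $\mathcal P$. Then $\mathcal A_{\mathcal P}$ is a multiple of $\mathcal A_{\mathcal P'}\circ S_t^{\otimes b}$, and $\mathcal A_{\mathcal P'}\circ W^{\otimes b}$ is bounded by (A3). Restrict to vectors of level $\mathbf n$ for the $L_n$ and level $0$ for the $\tilde L_n$. Proposition 9 gives
$$\int_{\mathbb R_+^b}|C_{\mathcal P}(Q+i\mathbf p)|^2N_{\mathbf n}(\mathbf p)\,d\mathbf p\le Ce^{-2t|\mathbf n|}.$$

Condition (1.1) forces the marked weights into $(0,Q)$, where Zamolodchikov's function $\Upsilon$ does not vanish. The only real zero of $\Upsilon(Q+ip)$ is a simple zero at $p=0$. The denominator of the DOZZ formula is entire, and the metric factor never vanishes. Hence $|C_{\mathcal P}|\ge c_R\prod_kp_k$ on $(0,R]^b$, and
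$$\int_{[0,R]^b}N_{\mathbf n}(\mathbf p)\prod_kp_k^2\,d\mathbf p\le C_Re^{-2t|\mathbf n|}.\tag{8.2}$$

**Step 2: degrees.** In the PBW basis, each $L_n$ has matrix entries of degree at most $1$ in $\Delta$. By the recursion after (1.2), the values of $\omega$ on PBW vectors of level $\mathbf n$ are therefore polynomials of degree at most $2|\mathbf n|$ in $\mathbf p$. The Shapovalov matrix at level $n$ has size $\mathsf p(n)\le e^{C\sqrt n}$ and entries of degree at most $2n$ in $p$.

Let $D_n$ be its determinant. By Cramer's rule,
$$N_{\mathbf n}(\mathbf p)=\frac{P_{\mathbf n}(\mathbf p)}{\prod_kD_{n_k}(p_k)},$$
where all the polynomials have degree at most $d:=Ce^{C\sqrt{|\mathbf n|}}$. The Kac formula reads
$$D_n(p)=\text{const}\cdot\prod_{r,s\ge1,\ rs\le n}\Big(p^2+\big(\tfrac{r\gamma}2+\tfrac{2s}\gamma\big)^2\Big)^{\mathsf p(n-rs)}.$$
So $|D_{n_k}'/D_{n_k}|\le d$ on $\mathbb R$.

**Step 3: from the integral to the maximum.** Let $M=\max_{[0,R]^b}N_{\mathbf n}$. Fix all variables but one, and restrict that one to an interval $I\subset[0,R]$ of length $1/d$. On $I$ the denominator varies by a factor of at most $e$. Markov's inequality gives
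$$\max_I|P_{\mathbf n}'|\le2d^3\max_I|P_{\mathbf n}|.$$
It follows that $|\nabla N_{\mathbf n}|\le Cd^3M$ on $[0,R]^b$.

So $N_{\mathbf n}\ge M/2$ on a subcube of side $c\,d^{-3}$. On any such cube, $\int\prod_kp_k^2\,d\mathbf p\ge c'd^{-9b}$. By (8.2),
$$M\le C_R\,d^{9b}e^{-2t|\mathbf n|}.$$
Since $d$ is subexponential in $|\mathbf n|$, this proves (8.1).

**Step 4: summation.** By (8.1), each term of (1.3) of total level $n$ is at most $C_Re^{-t'n}$ in absolute value when all $p_C\le R$, for some $t'>0$. There are $e^{O(\sqrt n)}$ such terms, and each is continuous in $\mathbf p$. The series therefore converges absolutely and locally uniformly.

Finally, if a block satisfies (1.1), so does each component of its double. So the result applies to $\Sigma^\#$. ∎
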